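\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\title{The two filtrations of the Torelli group beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
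\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\begin{abstract}
The Torelli group of a surface of genus $g$ is filtered by its lower central series and by the Johnson filtration. The two associated graded Lie algebras differ in degree $2$, by the core of the Casson invariant. Morita, Sakasai and Suzuki showed that for large $g$ there is no further rational difference up to degree $6$, and Naef and Willwacher extended this up to degree $g/3$. We prove that there is none up to degree $12g-C\sqrt g$, where $C$ is an absolute constant. The proof uses the Lie superalgebra $\mathfrak{gl}(m|m)$ to reduce a vanishing theorem for a graph complex to a statement about Lie algebras of dimension at most $5$ with an invariant cubic polynomial.
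\end{abstract}

\maketitle

\section{Introduction and statements of the main results}\label{sec:intro}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 6$, with mapping class group $\mathcal{M}_g$ and Torelli group $\mathcal{I}_g$. We write $\mathcal{I}_g(k)$ for the lower central series of $\mathcal{I}_g=\mathcal{I}_g(1)$. We write $\mathcal{M}_g(k)$ for the Johnson filtration, that is, for the kernel of the outer action of $\mathcal{M}_g$ on the class $k$ nilpotent quotient of $\pi_1\Sigma_g$. These filtrations define graded Lie algebras $\Gr\ft_g$ and $\fm_g$ with components
$$
\ft_g(k)=(\mathcal{I}_g(k)/\mathcal{I}_g(k+1))\otimes\Q,\qquad
\fm_g(k)=(\mathcal{M}_g(k)/\mathcal{M}_g(k+1))\otimes\Q,
$$
and the inclusions $\mathcal{I}_g(k)\subset\mathcal{M}_g(k)$ induce maps
\begin{equation}\label{eq:nat}
\ft_g(k)\longrightarrow \fm_g(k).
\end{equation}
The analogous objects for a surface with one boundary component are denoted by $\Gr\ft_{g,1}$ and $\fm_{g,1}$. The Johnson homomorphisms embed $\fm_{g,1}$ in the Lie algebra $\fh_{g,1}$ of symplectic derivations of positive degree of the free Lie algebra on $H_1(\Sigma_g;\Q)$.

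By Johnson \cite{j3}, the map \eqref{eq:nat} is bijective for $k=1$. It is not injective for $k=2$: Morita's homomorphism $d_1\colon\mathcal{M}_g(2)\to\Z$, the core of the Casson invariant, vanishes on $\mathcal{I}_g(3)$ but not on $\mathcal{M}_g(3)$ \cite{morita89}. Hain \cite{hain} proved that \eqref{eq:nat} is always onto, with kernel $\Q$ for $k=2$. For large $g$, bijectivity was obtained by Morita \cite{morita99} for $k=3$, and by Morita, Sakasai and Suzuki \cite[Theorem 1.2]{mss} for $k=4,5,6$.

Later, Kupers and Randal-Williams \cite{krw} showed that for $k\leq g/3$ the kernel is central and has trivial symplectic action. Naef and Willwacher \cite[Theorem 1]{nw}, building on their work with Felder \cite{fnw}, proved that it vanishes for $3\leq k\leq g/3$. This settles the stable conjecture made in \cite{mss}, and leaves the question of how far the two filtrations agree on a surface of given genus. Our main theorem enlarges the range $k\le g/3$ by a factor which tends to $36$.

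\begin{thm}\label{th:main}
There is an absolute constant $C$ with the following property. Put $k_g=12g-C\sqrt g$. Then for $3\leq k\leq k_g$ the natural maps give isomorphisms
$$
\ft_g(k)\cong\fm_g(k),\qquad \ft_{g,1}(k)\cong\fm_{g,1}(k).
$$
\end{thm}

The following consequence was proved for $k\le 7$ and large $g$ in \cite{mss}.

\begin{cor}\label{cor:fi}
For $3\leq k\leq k_g+1$, the group $\mathcal{I}_g(k)$ has finite index in the kernel of $d_1\colon\mathcal{M}_g(k)\to\Z$.
\end{cor}

The proof also gives information on the Johnson image in the same range. As in \cite{mss}, the grading of a Lie algebra induces a grading of its homology, called the weight and indicated by a subscript.

\begin{thm}\label{th:image}
Let $1\le w\leq k_g$.

$\mathrm{(i)}$ $H_j(\fm_{g,1})_w=0$ whenever $j<w$ and $j\leq\sqrt g$.

$\mathrm{(ii)}$ $\fm_{g,1}(w)=\fh_{g,1}(w)\cap\fm_{g',1}(w)$ for every $g'\geq g$.
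\end{thm}

\begin{remark}
The constant $C$ depends on the homology of finitely many explicit Koszul complexes, and we have not computed it. So our results add to \cite{nw} only when $g$ is large. We do not determine the optimal range. Remark \ref{rem:limit} explains why the method stops at the coefficient $12$.
\end{remark}

Section \ref{sec:h2} reduces the problem to a vanishing theorem for a graph complex. This reduction is taken from \cite{mss,fnw,nw}. The new part is the proof of the vanishing theorem beyond weight $g/3$. In Section \ref{sec:method} we pass from graphs to a complex of $\mathfrak{gl}(m|m)$-modules. Sections \ref{sec:small} and \ref{sec:fibre} study this complex at a fixed odd bilinear form, and Section \ref{sec:van} combines the resulting estimates. The main results are deduced in Section \ref{sec:proofs}. All constants implied by $O(\,\cdot\,)$ are absolute.

\section{The second homology group of $\fm_{g,1}$ and a graph complex}\label{sec:h2}

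We use the following results of Hain \cite{hain}, valid for $g\geq6$. The map $\Gr\ft_{g,1}\to\fm_{g,1}$ is onto, so that $\fm_{g,1}$ is the subalgebra of $\fh_{g,1}$ generated by $\fh_{g,1}(1)$. Its kernel $\mathfrak{i}$ has $\mathfrak{i}(1)=0$, and $\mathfrak{i}(2)\cong\Q$ is central. Moreover $\mathfrak{i}$ is isomorphic to the kernel of $\Gr\ft_g\to\fm_g$ by \cite[Proposition 3.1]{mss}, whose proof needs no further condition on $g$.

\begin{prop}[{\cite[Sections 2 and 3]{mss}}]\label{prop:h2}
If $H_2(\fm_{g,1})_w=0$ for $3\leq w\leq k$, then $\mathfrak{i}(w)=0$ for $3\leq w\leq k$.
\end{prop}

\begin{proof}
By the five-term exact sequence, $H_2(\fm_{g,1})$ maps onto $\mathfrak{i}/[\Gr\ft_{g,1},\mathfrak{i}]$. Since $\mathfrak{i}(2)$ is central, the claim follows by induction on $w$.
\end{proof}

From now on we extend scalars to $\C$ and put $H=H_1(\Sigma_g;\C)$. We consider finite graphs with hairs, possibly disconnected, whose vertices are labelled by integers $a\geq0$. A \emph{leg} of a vertex is a half-edge or a hair attached to it. A vertex with label $a$ and $n$ legs has \emph{weight} $2a-2+n$, which is required to be positive. The weight $w$ of a graph is the sum of the weights of its vertices. Note that a graph of weight $w$ has at most $3w$ legs.

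Let $\cC$ be spanned by such graphs, with hairs decorated multilinearly by $H$, where edges and hairs are odd. The differential $\delta$ is the sum of all ways of performing one of three operations:
\begin{itemize}
\item splitting a vertex into two vertices joined by an edge;
\item lowering a label by one and attaching a loop;
\item joining two hairs into an edge, with the intersection number of their decorations as coefficient.
\end{itemize}
The signs are fixed by the algebraic description in Section \ref{sec:method}. The weight $w$ part $\cC_w$ is a finite dimensional complex, graded by the number $e$ of edges.

The connected graphs, placed in degree $e-w+1$, span a differential graded Lie algebra $\fG$, whose bracket joins a hair of one graph to a hair of the other. It is the version with vertex labels of the Lie algebra $\mathsf{GC}_{(g),1}$ of \cite{fnw}. Its Chevalley--Eilenberg chain complex is $\cC$, so that
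\begin{equation}\label{eq:ce}
H^{\mathrm{CE}}_j(\fG)_w=H^{w-j}(\cC_w).
\end{equation}
The symbol $H^i(\fG)$ denotes the cohomology of the underlying complex of $\fG$.

\begin{prop}[\cite{fnw,nw}]\label{prop:trees}
We have $H^i(\fG)=0$ for $i<0$, and $H^0(\fG)$ is a Lie subalgebra of $\fh_{g,1}$ containing $\fm_{g,1}$.
\end{prop}

\begin{proof}
Filter $\fG$ by the genus $\ell$ of a graph, which is its first Betti number plus the sum of its labels. A connected graph with $n$ hairs has weight $w=2\ell-2+n$. In the associated graded complex, the part with $n$ hairs is obtained from the reduced cochain complex of the tropical moduli space $\Delta_{\ell,n}$ by tensoring over $\fS_n$ with $H^{\otimes n}\otimes\mathrm{sgn}$. Graphs with $e$ edges correspond to cells of dimension $e-1$.

For $\ell\geq1$ one has $\widetilde H^{e-1}(\Delta_{\ell,n})=0$ if $e<2\ell-2+n$ \cite[Theorem 1.6]{cgp}. So the ideal of graphs of positive genus has no cohomology in degrees $\leq0$. The quotient consists of trees. Its cohomology is the Lie algebra $\fh_{g,1}$, placed in degree $0$ \cite[Section 3.1]{nw}. Hence $H^{<0}(\fG)=0$ and $H^0(\fG)\subset\fh_{g,1}$.

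In weight $1$ the ideal is acyclic, since the vertex with label $1$ maps onto the loop. Thus $H^0(\fG)$ contains $\fh_{g,1}(1)$, which generates $\fm_{g,1}$.
\end{proof}

Everything will follow from the next theorem. For $w\leq g/3$ it is essentially due to Felder, Naef and Willwacher \cite{fnw}.

\begin{thm}\label{th:van}
There is an absolute constant $C$ such that $H^e(\cC_w)=0$ whenever $w\leq 12g-C\sqrt g$ and $e\geq\max(1,w-\sqrt g)$.
\end{thm}

\section{Method of proving Theorem \ref{th:van}}\label{sec:method}

We first describe $\cC$ by invariant theory, in the manner of Kontsevich \cite{kon} and Getzler--Kapranov \cite{gk}. We write $\Sym$ for symmetric powers of superspaces, $S$ and $\wedge$ for symmetric and exterior powers of ordinary spaces, and $\Pi$ for the change of parity.

Let $U=U_0\oplus U_1$ be a finite dimensional superspace. Let $F(U)$ be the free supercommutative algebra on the coefficients of a general even series
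$$
f=\sum_{2a-2+n>0}\hbar^a f_{a,n},\qquad f_{a,n}\in\Sym^nU.
$$
Thus the generators form one copy of $\Sym^nU^*$, of weight $2a-2+n$, for each pair $(a,n)$. The coefficient of a monomial has the parity of that monomial.

Consider the abelian Lie superalgebra $N=\Sym^2U^*$. An element $P\in N$ defines a second order operator $\Delta_P$ on $\Sym U$. Let $\{\ ,\ \}_P$ be its deviation from the Leibniz rule. We let $P$ act on $F(U)$ by the derivation
\begin{equation}\label{eq:flow}
f\longmapsto \hbar\Delta_Pf+\tfrac12\{f,f\}_P.
\end{equation}
These derivations preserve the weight. They supercommute, because \eqref{eq:flow} is the linear operator $\hbar\Delta_P$ applied to $\exp(f/\hbar)$. We also let $P$ act on
$$
M(U)=\Sym(U\otimes\Pi H)=\wedge(U_0\otimes H)\otimes S(U_1\otimes H)
$$
by contracting two factors, using $P$ and the intersection form. The cochain complex of $N$ with coefficients in $M(U)\otimes F(U)$ is
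$$
V(U)=K(U)\otimes F(U),\qquad K(U)=\Sym(\Pi\Sym^2U)\otimes M(U).
$$

Here $K$ is a polynomial functor of $U$, and $F$ is a polynomial functor of $U^*$. Let $K_\nu$ and $F_\nu$ be the corresponding $\fS_\nu$-modules. The summand of $V(U)$ on which the scalars act trivially is
\begin{equation}\label{eq:sw}
V^\circ(U)=\bigoplus_\nu\bigl(K_\nu\otimes F_\nu\otimes\End(U^{\otimes\nu})\bigr)_{\fS_\nu\times\fS_\nu}.
\end{equation}
Its differential is $\delta'+\delta''$. The term $\delta'$ comes from the action on $M$, and is induced by a differential on $K_\nu$. The term $\delta''$ comes from the action on $F$. It is induced by a map $K_\nu\otimes F_\nu\to K_{\nu+2}\otimes F_{\nu+2}$, independent of $U$, together with the map $\varphi\mapsto \varphi\otimes1\otimes1$ on the last factor.

Now replace $\End(U^{\otimes\nu})$ in \eqref{eq:sw} by $\C\fS_\nu$, and this last map by the inclusion $\C\fS_\nu\subset\C\fS_{\nu+2}$. The result is the complex $\cC$. Indeed, the generators of $F$ are the vertices, those of $K$ are the edges and hairs, and the permutation attaches the latter to the $\nu$ legs. The cochain degree is the number of edges.

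The following lemma controls $\delta'$. Much more precise results are proved by Sam, Snowden and Weyman \cite{ssw}.

\begin{lem}\label{lem:kostant}
Let $E$ be an ordinary vector space of dimension $s$.

$\mathrm{(i)}$ If $H^b(S^2E^*;\wedge(E\otimes H))$ has a non-zero component of degree $\nu$ in $E$, then $b\leq s\lfloor\nu/g\rfloor$.

$\mathrm{(ii)}$ If $s\leq g$, then $H^b(\wedge^2E^*;S(E\otimes H))=0$ for $b>0$.
\end{lem}

\begin{proof}
(i) The space $\wedge(E\otimes H)\otimes(\det E)^{-g}$ is a finite dimensional representation of $\mathfrak{sp}(E\oplus E^*)=S^2E^*\oplus\mathfrak{gl}(E)\oplus S^2E$, in which $S^2E^*$ acts by contraction \cite{howe}. Use the torus characters of $E^*$ as coordinates, and put $\rho=(s,\dots,1)$. By Kostant's theorem \cite{kostant}, each $\mathfrak{gl}(E)$-constituent of its $b$-th cohomology has highest weight $y-\rho$, where $y_1>\dots>y_s$ and $b$ is the number of pairs $i\leq j$ with $y_i+y_j<0$. If $k$ of the $y_i$ are negative, then $b\leq ks$. After removing the twist by $\det E$, the highest weight vector has degree $g+\rho_i-y_i\geq 0$ in the $i$-th basis vector of $E$. Hence $\nu\geq kg$.

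(ii) The complex is dual to the Koszul complex of the $\binom s2$ quadrics $h_i\cdot h_j$ on $H^s$. The $s$-tuples spanning an isotropic subspace of dimension $k\le s$ form a variety of dimension $k(2g-k)-\binom k2+ks\leq 2gs-\binom s2$. So the quadrics form a regular sequence.
\end{proof}

If $3w<g$, then $\nu<g$ throughout $\cC_w$. By (i), applied with $s\geq\nu$, the $\delta'$-cohomology lies in degree $0$. Filtering by $\nu$ gives Theorem \ref{th:van} in this case.

For larger $w$ we take $U=\C^{m|m}$. Write $\fg=\mathfrak{gl}(U)=\fg_0\oplus\fg_1$ and $G=\GL(U_0)\times\GL(U_1)$. The point of the next proposition is that $m=O(\sqrt w)$ suffices.

\begin{prop}\label{prop:super}
Suppose $H^e(\cC_w)\neq0$ with $e\geq1$. Then there are integers $m$ and $p$, with $1\leq m\leq\sqrt{3w}$ and $0\leq p\leq 3w/2$, such that for $U=\C^{m|m}$
$$
\bigl(S^p\fg_1\otimes H^{e+p}(V(U)_w)\bigr)^G\neq0.
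$$
\end{prop}

\begin{proof}
Let $\varepsilon_\mu\in\C\fS_\nu$ be the central idempotent of a Young diagram $\mu$. The \emph{rank} of $\mu$ is the number of its diagonal boxes, that is, of its boxes of content $0$. If $|\lambda|=|\mu|+2$, then $\varepsilon_\lambda\varepsilon_\mu=0$ unless $\mu\subset\lambda$. So the diagrams of rank $\geq m$ define a subcomplex of $\cC_w$. Let $\cC(m)$ be the subquotient given by the diagrams of rank exactly $m$, and choose $m$ with $H^e(\cC(m))\neq0$. Since $2e\le\nu\leq3w$, we have $1\le m\le\sqrt{3w}$. Put $U=\C^{m|m}$.

Using the supertrace, define a $\fg$-invariant map of $\fS_\nu$-bimodules
$$
\Theta\colon\End(U^{\otimes\nu})\to\C\fS_\nu,\qquad \Theta(\varphi)=\sum_\sigma\mathrm{str}(\varphi\sigma^{-1})\,\sigma.
$$
The partial supertrace over the last factor of $U^{\otimes(\nu+1)}$ kills $\sigma\in\fS_\nu$, because $U$ has superdimension $0$, and it sends $(i\ \nu+1)\sigma$ to $\sigma$. Therefore
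$$
\Theta(\varphi\otimes1)=J_{\nu+1}\Theta(\varphi),\qquad J_{\nu+1}=\sum_{i\leq\nu}(i\ \nu+1).
$$
The product $J_{\nu+1}J_{\nu+2}$ of Jucys--Murphy elements acts on $\varepsilon_\lambda\varepsilon_\mu$ by the product of the contents of the two boxes of $\lambda/\mu$ (see \cite{ov}). This is zero exactly when the ranks of $\lambda$ and $\mu$ differ. Let $c_\mu$ be the product of the non-zero contents of $\mu$. It follows that
$$
\varphi\longmapsto\sum_{\mathrm{rank}\,\mu=m}c_\mu^{-1}\varepsilon_\mu\Theta(\varphi)
$$
induces a $\fg$-invariant chain map $\Psi\colon V^\circ(U)_w\to\cC(m)$.

By Berele--Regev \cite{br} and Sergeev \cite{sergeev}, $U^{\otimes\nu}=\bigoplus_\mu[\mu]\otimes U_\mu$. Here $\mu$ runs over the diagrams of rank $\leq m$, $[\mu]$ is the irreducible $\fS_\nu$-module, and the $U_\mu$ are pairwise non-isomorphic irreducible highest weight $\fg$-modules. If $\mu$ has rank $m$, then $U_\mu$ is typical: the pairings of its $\rho$-shifted highest weight with the positive odd roots are the hook lengths of the boxes $(i,j)$ with $i,j\leq m$. By Kac \cite{kac}, it is then projective among the finite dimensional $\fg$-modules which are semisimple over $\fg_0$.

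Let $V'\subset V^\circ(U)_w$ be the sum of the terms $\Hom(U_\lambda,U_\mu)$ in \eqref{eq:sw} with $\lambda$ and $\mu$ both of rank $m$. It is a subcomplex, since the differential can only enlarge diagrams, and it consists of projective $\fg$-modules. The $\fg$-coinvariants of $\Hom(U_\lambda,U_\mu)$ vanish for $\lambda\neq\mu$. For $\lambda=\mu$ the supertrace identifies them with $\C$. On $\End([\mu])\otimes\End(U_\mu)$, the map $\Theta$ is a non-zero multiple of $1\otimes\mathrm{str}$ by Fourier inversion. Hence $\Psi$ induces an isomorphism $V'_\fg\cong\cC(m)$.

For a complex $X$ of $\fg$-modules, let $B(X)=\bigoplus_p(S^p\fg_1\otimes X)_G$ be the total chain complex of the pair $(\fg,\fg_0)$, with $S^p\fg_1$ in degree $-p$. By projectivity, the composite
$$
B(V')\longrightarrow B(V^\circ(U)_w)\longrightarrow (V^\circ(U)_w)_\fg\overset{\Psi}{\longrightarrow}\cC(m)
$$
is a quasi-isomorphism. So $H^e(B(V^\circ(U)_w))\neq0$. Filtering by $p$, we find $p$ with $(S^p\fg_1\otimes H^{e+p}(V^\circ(U)_w))^G\ne0$. This forces $2(e+p)\leq3w$.
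\end{proof}

We will regard $V(U)$ as a complex of vector bundles on the space of odd elements $P\in N$. For odd $P$ the derivation \eqref{eq:flow} is a differential, and its cohomology is governed by the equation $\hbar\Delta_Pf+\frac12\{f,f\}_P=0$. We study the lowest order terms of this equation next.

\section{Lie algebras of dimension at most $5$ with an invariant cubic}\label{sec:small}

Let $Q=Q_0\oplus Q_1$, where $Q_0$ is even with basis $x_1,\dots,x_r$, and $Q_1=Q_0^*$ is odd with dual basis $\theta_1,\dots,\theta_r$. Then $\Sym Q$ is the algebra of polyvector fields on $Q_0^*$. The operator $\Delta=\sum_i\partial^2/\partial x_i\partial\theta_i$ is the divergence, and its bracket $\{\ ,\ \}$ is the Schouten bracket up to sign. We abbreviate $\partial/\partial x_i$ to $\partial_i$.

A \emph{load} is a system of real numbers $0\leq\alpha_i\leq\kappa\leq\frac{17}{18}$, for $1\le i\le r$. It gives $x_i$ the load $\alpha_i$, gives $\theta_i$ the load $\beta_i=\kappa-\alpha_i$, and extends additively to monomials. We call it \emph{admissible} if
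\begin{enumerate}
\item[(A1)] $\sum_i\alpha_i\geq6(1-\kappa)$;
\item[(A2)] every cubic monomial and every even quartic monomial has load $\le 2$.
\end{enumerate}

\begin{prop}\label{prop:load}
Let $1\leq r\leq5$, and let $f_3\in\Sym^3Q$ be even, with $\Delta f_3=0$ and $\{f_3,f_3\}=0$. Then there are a basis of $Q_0$ and an admissible load such that every monomial occurring in $f_3$, or in an element $q\in\Sym^2Q$ with $\{f_3,q\}=0$, has load $\leq1$.
\end{prop}

\begin{proof}
Write $f_3=c+\pi$, with $c\in S^3Q_0$ and $\pi=\sum_{i<j}[x_i,x_j]\theta_i\theta_j$. The equations say that $[\ ,\ ]$ makes $Q_0$ a unimodular Lie algebra $\fq$, and that $c$ is invariant. An odd element $q$ with $\{f_3,q\}=0$ is a derivation of $\fq$ which kills $c$. These derivations form a Lie algebra $\fd$ containing $\mathrm{ad}\,\fq$. Call a subspace of $\fq$ \emph{stable} if $\fd$ preserves it. The centre $\fz$ is stable, and so is the smallest subspace $\fa$ with $c\in S^3\fa$.

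If $r\leq2$, then $\pi=0$ by unimodularity. For $r=2$ and $c=0$, take $\alpha_i=\frac49$ and $\kappa=\frac89$. Otherwise take $\alpha_i=\frac13$ and $\kappa=1-\frac r{18}$. These loads are admissible, and the monomials of $c$ have load $1$. The only quadratic monomial of load $>1$ is $\theta_1\theta_2$ in the second case. It cannot occur in $q$, since $c\neq0$.

Let $r\geq3$. We claim that one of the cases of Table \ref{tab:loads} occurs. There $\C y$ is a stable line and $\fb$ is a stable abelian subalgebra. The last column gives the $\alpha_i$ in a basis adapted to the subspaces named in it.

\begin{table}[h]
\caption{Loads for $3\leq r\leq5$}\label{tab:loads}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|c|l|}
\hline
 & hypothesis & $\kappa$ & $\alpha_i$\\
\hline
(a) & $[\fq,\fq]\subset\fa\subset\fz$ & $\frac56$ & $\frac13$ on $\fa$, else $\frac12$\\
(b) & $\fa$ abelian, $\dim\fa\leq3r-9$ & $\frac34$ & $\frac13$ on $\fa$, else $\frac12$\\
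(c) & $r\geq4$, $c\in y\,S^2\fq$ & $\frac34$ & $0$ on $y$, else $\frac12$\\
(d) & $r=5$, $\dim\fb=2$, $c\in\fq\,S^2\fb$ & $\frac34$ & $\frac14$ on $\fb$, else $\frac12$\\
(e) & $r=5$, $\fz=\C y\oplus\C y'$, $c\in y\,S^2\fq+S^3\fz$ & $\frac{13}{18}$ & $\frac19$ on $y$, $\frac13$ on $y'$, else $\frac49$\\
\hline
\end{tabular}
\end{table}

We first check that these loads work. In each case (A1) holds, the monomials of $c$ have load $\leq1$, and
$$
\alpha_i\leq\tfrac12,\qquad \beta_i+\beta_j\leq1\quad(i\neq j).
$$
These inequalities give (A2), and show that all even quadratic monomials have load $\le1$. If $x_k\theta_j$ occurs in an element of $\fd$, then $\alpha_k\leq\alpha_j$ by stability, so its load is at most $\kappa$. Finally let $x_k\theta_i\theta_j$ occur in $\pi$. In case (a) its load is $\frac13+\frac13+\frac13$. In the other cases the subspace $\fa$, $\C y$, $\fb$ or $\fz$ is abelian, so we may assume that $x_i$ lies outside it. Then $\beta_i=1-\kappa$, and $x_k\theta_j$ occurs in $\mathrm{ad}\,x_i\in\fd$. So the load is at most $1$.

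It remains to prove the claim. If $\fq$ is abelian we are in case (a), so let $\pi\neq0$.

Suppose $r=3$. By unimodularity
\begin{equation}\label{eq:phi}
\pi=\partial_1\phi\,\theta_2\theta_3+\partial_2\phi\,\theta_3\theta_1+\partial_3\phi\,\theta_1\theta_2
\end{equation}
for some non-zero $\phi\in S^2\fq$. If $c=0$ we are in case (b). Otherwise invariance means $dc\wedge d\phi=0$, and Euler's identity shows that $c^2$ is proportional to $\phi^3$. Thus $\phi=y^2$ and $c\in\C y^3$ for some $y\in\fq$. Then $\fq$ is the Heisenberg algebra with centre $\fa=\C y$, which is case (a).

Suppose $r\geq4$. If $\fa$ is abelian, then $\dim\fa\le r-1\le 3r-9$, which is case (b). If $c\ne 0$ has a repeated linear factor $y$, then $\C y$ is stable, which is case (c). So assume that $\fa$ is not abelian and that $c$ has no repeated factor. The quadrics $\partial_ic$ then have no common factor. They form a vector in the kernel of the skew matrix $A=([x_i,x_j])$ over the function field of $\fq^*$. Hence $A$ has rank $2$, or else $A$ has rank $4$ and $r=5$.

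\emph{Rank $4$.} The kernel is spanned by the vector of signed principal $4\times4$ Pfaffians, which are also quadrics. Therefore $\partial_ic$ is a constant multiple of the Pfaffian omitting $i$. No semisimple Lie algebra has dimension $5$, so the last non-zero term $\fb$ of the derived series of the radical is a non-zero stable abelian ideal. Take a basis adapted to $\fb$, and consider the Pfaffians omitting an index $i$ with $x_i\notin\fb$. If $\dim\fb\geq3$ they vanish, so $\fa\subset\fb$, contrary to assumption. If $\dim\fb=2$ they lie in $S^2\fb$, which gives (d). If $\fb=\C y$ they are divisible by $y$, which gives (c).

\emph{Rank $2$.} The values of $\pi$ at the points of $\fq^*$ form a linear space of decomposable $2$-forms. Such a space has a common factor, or is the exterior square of a $3$-dimensional space. In the first case we may write $\pi=\theta_1v$, where $v\neq0$ does not involve $\theta_1$. Invariance gives $\partial_1c=0$. So $\fa$ lies in the abelian subalgebra spanned by $x_2,\dots,x_r$, a contradiction.

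In the second case we may assume that $\pi$ involves only $\theta_1,\theta_2,\theta_3$, and that $\fz$ is spanned by the $x_i$ with $i>3$. Unimodularity again gives \eqref{eq:phi}, now with $\partial_1\phi,\partial_2\phi,\partial_3\phi$ linearly independent. By invariance, there is $y\in\fq$ with $\partial_ic=y\,\partial_i\phi$ for $i\leq3$. Comparing mixed partial derivatives gives $\partial_iy=0$ for $i\leq3$. Thus $y\in\fz$ and $c-y\phi\in S^3\fz$, and $y\neq0$ because $\fa$ is not abelian. The line $\C y$ is stable, since $y$ is the greatest common divisor of the derivatives of $c$ along the annihilator of $\fz$. This is case (c) if $r=4$, and case (e) if $r=5$.
\end{proof}

\section{An estimate at a fixed odd form}\label{sec:fibre}

Let $U=\C^{m|m}$, and let $P\in U_0^*\otimes U_1^*\subset N$ have rank $r\geq1$. Write $U=Q\oplus R$, where $R=R_0\oplus R_1$ is the radical of $P$ and $Q$ is as in Section \ref{sec:small}, with $\Delta_P=\Delta$. Let $\delta_P$ be the differential \eqref{eq:flow} on $F=F(U)$. It commutes with
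$$
L=\GL(Q_0)\times\GL(R_0)\times\GL(R_1),
$$
where $\GL(Q_0)$ acts on both $Q_0$ and $Q_1=Q_0^*$.

Fix a homogeneous basis of $R$ and give its elements load $0$. A generator of $F$ is the coefficient of some $\hbar^au_1\cdots u_n$, where the $u_i$ are basis vectors. We call these its \emph{letters}. For a product of generators, let $t$ be the number of letters in $Q_1$, and let $\chi_i$ be the number of letters $x_i$ minus the number of letters $\theta_i$. The differential $\delta_P$ raises $t$ by one. We call $\chi\in\Z^r$ the \emph{charge}; the diagonal torus of $\GL(Q_0)$ acts by the character $-\chi$. Given a load, we define the \emph{surplus} to be the total load of the letters minus the weight, that is,
$$
\kappa t+\langle\alpha,\chi\rangle-w.
$$
Every generator has surplus at most $2$.

\begin{prop}\label{prop:fibre}
Let $T$ be an irreducible $\GL(Q_0)$-submodule of $H^t(F_w,\delta_P)$. Then there are a charge $\chi$ occurring in $T$ and a load such that
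$$
\kappa t+\langle\alpha,\chi\rangle\leq w+O(m).
$$
The load is admissible if $r\leq5$, and it is $\alpha_i=\frac13$, $\kappa=\frac23$ if $r\geq6$.
\end{prop}

\begin{proof}
If $r\geq6$, there are at most $3w$ letters and each has load $\leq\frac13$, so the claim is clear. Let $r\leq5$. We pass several times to an associated graded complex, which can only enlarge the cohomology as a representation. All modules below are taken homogeneous in $w$ and $t$.

\emph{Step 1.} Write $F=A\otimes F'$, where $A$ is generated by
\begin{itemize}
\item the even coefficients of $f_{0,3}$ with at most one letter in $R$,
\item the odd coefficients of $f_{0,4}$ with at most one letter in $R$,
\item the coefficients of the monomials $\hbar\theta_i$,
\end{itemize}
and $F'$ is generated by the remaining coefficients. The even generators of $A$ are the coordinates of an even cubic $f_3\in\Sym^3Q$ and of elements $q_z\in\Sym^2Q$. There is one $q_z$ for each basis vector $z$ of $R$, and it has the parity of $z$.

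Each term of $\delta_P$ changes the number of odd generators by $\pm1$. A first filtration retains only the terms which lower it. A second one, by the number of odd generators of $F'$, removes the differential of $F'$. What remains is $A\otimes F'$, where $A$ is now the Koszul complex of the equations
\begin{equation}\label{eq:mc}
\Delta f_3=0,\qquad\{f_3,f_3\}=0,\qquad\{f_3,q_z\}=0.
\end{equation}
So $T$ occurs in $H(A)\otimes F'$.

For any admissible load, every monomial of $F'$ has surplus at most $O(m)$. To see this, recall that each letter has load $<1$. Hence a generator has surplus $\leq0$ if $a\geq1$, or if it has at least two letters in $R$. By (A2), the same holds if it has one letter in $R$ and $n\geq4$. It also holds if there is no letter in $R$ and the monomial has an even quartic divisor, which is automatic for $n\geq5$. The only other generators of $F'$ are the odd coefficients of $f_{0,3}$ with at most one letter in $R$. There are $O(m)$ of these, and each has square zero.

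\emph{Step 2.} We reduce to the case where $R$ has bounded dimension. The even generators of $A$ which involve $R$ form $r^2\leq25$ copies of $R_0^*$ and $r^2$ copies of $R_1^*$. There are $O(m)$ odd generators. By the formulas of Cauchy and Pieri, each Young diagram for $\GL(R_0)$ or $\GL(R_1)$ occurring in $A$ has at most $O(m)$ boxes below its $25$th row.

Let $R'$ be spanned by the first $\min(25,m-r)$ basis vectors of $R_0$ and of $R_1$. Taking extremal vectors for $\GL(R_0)\times\GL(R_1)$, we see that each $\GL(Q_0)$-type in $H(A)$ occurs in the cohomology of a summand of $A$ with $O(m)$ letters outside $Q\oplus R'$. Filter this summand by the number of odd generators containing such a letter. We conclude that $T$ occurs in
$$
H(A')\otimes T_1\otimes F',
$$
where $A'$ is the Koszul complex of \eqref{eq:mc} for $R'$, and $T_1$ is spanned by products of $O(m)$ generators. The surplus on $T_1$ is at most $O(m)$.

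\emph{Step 3.} There are only finitely many possibilities for $A'$, and they do not depend on $g$. Let $Z$ be the reduced variety defined by \eqref{eq:mc} for $R'$. The module $H(A')$ is finitely generated over the polynomial ring of even generators, and is killed by a power of the ideal of $Z$. Filter it by the powers of this ideal. The associated graded module is an equivariant quotient of $\cO(Z)\otimes T_0$, for a fixed finite dimensional $T_0$. So $T$ occurs in $T'\otimes T''$, where $T'\subset\cO(Z)$ is irreducible and $T''\subset T_0\otimes T_1\otimes F'$. For any admissible load, all charges of $T''$ have surplus at most $O(m)$.

Choose a point of $Z$ at which $T'$ does not vanish identically. By Proposition \ref{prop:load}, after moving the point by $\GL(Q_0)$, there is an admissible load for which all its non-zero coordinates have surplus $\leq0$. Some torus eigenvector in $T'$, of charge $\chi'$ say, is non-zero at this point. A homogeneous lift of it contains a monomial in the non-zero coordinates. So $\chi'$ has surplus $\leq0$.

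Since $T'$ is irreducible, it embeds in $T\otimes(T'')^*$. Hence there is a charge $\chi''$ of $T''$ such that $\chi=\chi'+\chi''$ is a charge of $T$. Its surplus is at most $O(m)$.
\end{proof}

\section{Proof of Theorem \ref{th:van}}\label{sec:van}

We combine local cohomology along a stratification with estimates of torus characters, a strategy familiar from Teleman \cite{teleman}. By enlarging $C$ we may assume that $g$ is large. The case $3w<g$ was settled in Section \ref{sec:method}. So suppose that
$$
g/3\leq w\leq12g,\qquad e\geq w-\sqrt g,\qquad H^e(\cC_w)\neq0.
$$
We must show that $w\geq12g-O(\sqrt g)$. Take $m$, $p$ and $U$ from Proposition \ref{prop:super}. Then $m\leq6\sqrt g\leq g$ and $p\leq18g$. If $E$ is one of the spaces $U_1,Q_1,R_0,R_1$, we write $\deg_E$ for the number of tensor factors $E$ minus the number of factors $E^*$.

\medskip
\emph{Step 1: stratification by rank.} The even part of $N$ is $N_0=S^2U_0^*\oplus\wedge^2U_1^*$, of dimension $m^2$. Regard the odd part $Y=U_0^*\otimes U_1^*$ as an affine space. Then
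$$
\cV=S^p\fg_1\otimes V(U)_w=\cO(Y)\otimes S^p\fg_1\otimes\wedge N_0^*\otimes M(U)\otimes F_w
$$
has an $\cO(Y)$-linear differential. We regrade $\cV$ by the cochain degree minus $\deg_{U_1}$. This puts $\cO(Y)$ in degree $0$, and does not change the degree of $G$-invariant elements. Thus $\cV$ is a complex of $G$-equivariant vector bundles of finite rank on $Y$, with $H^{e+p}(Y;\cV)^G\neq0$. Only finitely many of its terms matter in what follows.

Let $Y_r\subset Y$ be the $G$-orbit of forms of rank $r$, and put $s=m-r$. Choose $P\in Y_r$, and write $U=Q\oplus R$ as in Section \ref{sec:fibre}, now allowing $r=0$. The normal space to $Y_r$ at $P$ is $\cN=R_0^*\otimes R_1^*$, of dimension $s^2$. The stabilizer of $P$ has Levi factor $L$, and its unipotent radical has Lie algebra
$$
\fu=\Hom(Q_0,R_0)\oplus\Hom(Q_1,R_1).
$$

By the long exact sequences of local cohomology, there is an $r$ such that $H^{e+p}_{Y_r}(Y_{\geq r};\cV)^G\neq0$. Here $Y_{\geq r}$ is the open set of forms of rank $\geq r$. The local cohomology sheaves of $\cO$ along the smooth subvariety $Y_r$ are concentrated in degree $s^2$. In that degree, the filtration by order of pole has as quotients the homogeneous bundles with fibres $S^a\cN\otimes\det\cN$, for $a\geq0$. The invariant cohomology of a homogeneous bundle with fibre $X$ is $H^*(\fu;X)^L$. Consequently there are $a,j\geq0$ such that
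\begin{equation}\label{eq:loc}
\bigl(\wedge^j\fu^*\otimes S^a\cN\otimes\det\cN\otimes H^{e+p-s^2-j}(\cV|_P)\bigr)^L\neq0.
\end{equation}

\medskip
\emph{Step 2: the fibre.} The differential of $\cV|_P$ is the sum of the action of $P$ and the cochain differential of $N_0$. Put $N_R=S^2R_0^*\oplus\wedge^2R_1^*\subset N_0$. Write $M(U)=M(Q)\otimes M(R)$, and filter $\cV|_P$ by twice the degree in $\wedge N_0^*$ plus the degree in $M(R)$. The action of $P$ preserves this number, and so do the terms given by the action of $N_R$ on $M(R)$. All other terms raise it. So the associated graded complex is
$$
S^p\fg_1\otimes\wedge(N_0/N_R)^*\otimes C^*(N_R;M(R))\otimes(M(Q),P)\otimes(F_w,\delta_P).
$$

The complex $(M(Q),P)$ is a tensor product of $2gr$ copies of $\wedge[\xi]\otimes\C[\eta]$ with differential $\partial_\xi\partial_\eta$. Here $\xi$ runs through a basis of $Q_0\otimes H$, and $\eta$ through the dual basis of $Q_1\otimes H$. The cohomology of each copy is spanned by $\xi$. Hence the cohomology of $M(Q)$ is $(\det Q_0)^{2g}$.

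By \eqref{eq:loc} there is therefore a non-zero $L$-invariant element in $X\otimes H^t(F_w,\delta_P)$, for some $t$, $b$ and $b'$, where
\begin{align*}
X={}&\wedge^j\fu^*\otimes S^a\cN\otimes\det\cN\otimes S^p\fg_1\\
&\otimes\wedge^{b'}(N_0/N_R)^*\otimes H^b(N_R;M(R))\otimes(\det Q_0)^{2g}.
\end{align*}
This element has $\deg_{R_0}=\deg_{R_1}=0$, and we may take it homogeneous with $\deg_{Q_1}=-n$ for some $n$. Now $\deg_{U_1}$ is $0$ on $\fu$ and $-1$ on $\cN$. So the factors coming from $\cV|_P$ have total degree $b+b'+n-a-s^2$. Comparison with \eqref{eq:loc} gives
$$
n=e+p+a-b-b'-j.
$$

Clearly $j\leq2rs$ and $b'\leq m^2-s^2\leq2rm$. To bound $b$, let $\nu$ be the degree in $R_0$ of the factor $H^b(N_R;M(R))$. Since $\deg_{R_0}=0$ in total, and $j+s^2\leq m^2\leq36g$, we have
$$
\nu\leq j+a+s^2+p+3w\leq a+90g.
$$
The two parts of Lemma \ref{lem:kostant} give $b\leq s\nu/g\leq a+90m$. Therefore
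\begin{equation}\label{eq:n}
n\geq e+p-90m-4rm.
\end{equation}

\medskip
\emph{Step 3: conclusion.} If $r=0$, then $n=0$, and \eqref{eq:n} gives $w=O(\sqrt g)$. For large $g$ this contradicts $w\geq g/3$. So $r\geq1$.

There is an irreducible $\GL(Q_0)$-module $T\subset H^t(F_w,\delta_P)$ whose dual occurs in the part of $X$ with $\deg_{Q_1}=t-n$. Take $\chi$ and the load from Proposition \ref{prop:fibre}. Then this part of $X$ contains a vector on which the torus of $\GL(Q_0)$ acts by the character $\chi$. Let $\gamma$ be the diagonal operator on $U$ which multiplies each basis vector by its load. It acts on that vector by $\kappa(t-n)+\langle\alpha,\chi\rangle$.

On the other hand, the eigenvalues of $\gamma$ on $U$ lie in $[0,\kappa]$. So they are $\geq-\kappa$ on $\fg_1$ and on $\fu^*$, and $\geq0$ on $N_0^*$. They vanish on the factors built from $R$. It follows that
$$
\kappa(t-n)+\langle\alpha,\chi\rangle\geq2g\sum_i\alpha_i-\kappa(p+j).
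$$
We combine this with Proposition \ref{prop:fibre}, with \eqref{eq:n}, and with $e\geq w-\sqrt g$. The terms in $p$ cancel, and we obtain
$$
(1-\kappa)\,w\geq2g\sum_i\alpha_i-C'r\sqrt g
$$
for an absolute constant $C'$.

If $r\leq5$, then (A1) and $1-\kappa\geq\frac1{18}$ give $w\geq12g-90C'\sqrt g$. If $r\geq6$, then for large $g$
$$
w\geq r\,(2g-3C'\sqrt g)\geq12g-18C'\sqrt g.
$$
This proves Theorem \ref{th:van}.\qed

\section{Proofs of the main results}\label{sec:proofs}

Let $C$ be the constant of Theorem \ref{th:van}.

\begin{prop}\label{prop:model}
In weights $w\leq k_g$, the cohomology of $\fG$ is $\fm_{g,1}$, placed in degree $0$, and $H_j(\fm_{g,1})_w\cong H^{w-j}(\cC_w)$.
\end{prop}

\begin{proof}
We show by induction on $w$ that $H^i(\fG)_w=0$ for $i\ne0$. By Proposition \ref{prop:trees} we need only consider $i>0$. Filter $\cC_w$ by the number of connected components. By the induction hypothesis, the quotient of $\cC_w$ by the connected graphs has homology only in Chevalley--Eilenberg degrees $\geq2$. So $H^i(\fG)_w$ injects into $H^{\mathrm{CE}}_{1-i}(\fG)_w$. This group is zero by \eqref{eq:ce} and Theorem \ref{th:van}.

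Hence, up to weight $k_g$, the differential graded Lie algebra $\fG$ is quasi-isomorphic to $\mathfrak{l}=H^0(\fG)$, and $H_j(\mathfrak{l})_w\cong H^{w-j}(\cC_w)$. By Theorem \ref{th:van}, $H_1(\mathfrak{l})_w=0$ for $2\leq w\leq k_g$. So in this range $\mathfrak{l}$ is generated by its weight $1$ part. By Proposition \ref{prop:trees} it agrees there with $\fm_{g,1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Proposition \ref{prop:model} and Theorem \ref{th:van} give $H_2(\fm_{g,1})_w=0$ for $3\leq w\leq k_g$. By Proposition \ref{prop:h2}, the common kernel $\mathfrak{i}$ of the two surjections vanishes in these weights.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fi}]
We argue as in \cite[Section 7]{mss}. The Torelli group is finitely generated \cite{j1}, so $\mathcal{M}_g(k)/\mathcal{I}_g(k)$ is a finitely generated nilpotent group. By Theorem \ref{th:main} its Hirsch length is
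$$
\sum_{i<k}\bigl(\dim\ft_g(i)-\dim\fm_g(i)\bigr)=1.
$$
The surjectivity of \eqref{eq:nat} implies that $\mathcal{I}_g(3)\mathcal{M}_g(k)$ has finite index in $\mathcal{M}_g(3)$. So $d_1$ is non-zero on $\mathcal{M}_g(k)/\mathcal{I}_g(k)$. Its kernel has Hirsch length $0$, and is therefore finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:image}]
Part (i) follows from Proposition \ref{prop:model} and Theorem \ref{th:van}.

For (ii), let $\fG'\supset\fG$ be the graph Lie algebra for genus $g'$. The associated graded complexes in the proof of Proposition \ref{prop:trees} depend only on the vector space $H$, so the inclusion splits on them. That proof therefore applies to $\fG'/\fG$, and shows that $H^0(\fG'/\fG)$ injects into $\fh_{g',1}/\fh_{g,1}$. An element of $\fh_{g,1}(w)\cap\fm_{g',1}(w)$ thus lies in $H^0(\fG')$ and maps to zero in $H^0(\fG'/\fG)$. So it comes from $H^0(\fG)_w=\fm_{g,1}(w)$. The opposite inclusion is clear.
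\end{proof}

\begin{remark}\label{rem:limit}
The coefficient $12$ is twice the number $6$ in (A1). It is attained by $\fq=\mathfrak{sl}_2$, whose Casimir element $\phi$ gives a solution $f=\pi+\phi^2$ of the full equation $\hbar\Delta f+\frac12\{f,f\}=0$. Suppose that, in some basis, all monomials of this $f$ have surplus $\leq0$. Summing over a non-zero term of the determinant of $\phi$, and using \eqref{eq:phi}, one finds $6\kappa-3\leq\sum\alpha_i\leq\frac32$. This forces $\sum\alpha_i\leq6(1-\kappa)$. So no other choice of loads can raise the coefficient. This limits only the method: it does not produce a kernel of \eqref{eq:nat} near degree $12g$.
\end{remark}

\begin{problem}
Determine the supremum of the numbers $c$ such that, for all large $g$, the map \eqref{eq:nat} is an isomorphism for $3\leq k\leq cg$. By Theorem \ref{th:main} it is at least $12$.
\end{problem}

\end{document}
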